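\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{euscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\Zp{\mathbb{Z}_{(p)}}
\def\R{\mathbb{R}}
\def\Sph{\mathbb{S}}
\def\ot{\otimes}
\def\la{\longrightarrow}
\def\Le{\EuScript L}
\def\X{\EuScript X}
\def\Lie{\mathrm{Lie}}
\def\Kos{\mathrm{Kos}}
\def\End{\mathrm{End}}
\def\Conf{\mathrm{Conf}}
\def\tfib{\mathrm{tfib}}
\def\wB{\widetilde{B}}
\def\wN{\widetilde{N}}

\begin{document}

\title[Derived Lie functors and the growth of torsion]{Derived Lie functors and the growth of torsion in suspensions of finite characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The order of an element in a homotopy group is usually the outcome of a long chain of extension problems, and few general statements about such orders are known. One of the oldest is due to M.~G.~Barratt \cite{Barratt}. The \emph{characteristic} of a suspension $W$ is the order of its identity map in the group $[W,W]$. Barratt showed that a $c$-connected double suspension $W$ of characteristic $p^r$ satisfies
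\begin{equation}\label{barratt}
p^{r+k}\,\pi_j(W)=0\qquad\text{for } j\le p^{k+1}c
\end{equation}
(see also \cite[\S 4]{GW}). This estimate allows one further factor of $p$ each time the range of degrees is multiplied by $p$. It raises two problems. The first is to find the true rate of growth. The second is to decide whether a double suspension of finite characteristic has a \emph{homotopy exponent}, in other words whether some power of $p$, however large, annihilates all of its homotopy groups.

\bigskip

The growth permitted by \eqref{barratt} has long been thought to be an artefact of the proof. F.~Cohen, J.~Moore and J.~Neisendorfer found elements of order $p^{r+1}$ in the homotopy of mod $p^r$ Moore spaces at odd primes, and proved that these spaces have an exponent \cite{CMN}, \cite{CMN2}. Neisendorfer showed that the exponent is $p^{r+1}$ \cite{Nei}, and S.~Theriault obtained the corresponding bound for $p=2$ and $r\geq 6$ \cite{The}. Barratt's conjecture predicts the bound $p^{r+1}$ for every double suspension of characteristic $p^r$. It motivated Cohen's combinatorial study of loop suspensions \cite{Cohen}, which was continued in \cite{GW} and \cite{HW}, and it is recorded as open in \cite[Conjecture 7.4.7]{YH}. Of course, the failure of this particular numerical value would not answer either of the two problems above, since some other function of $p$ and $r$ might take its place.

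\bigskip

We solve both problems here. Fix a prime power $p^r>2$. For a real number $\lambda>1$, let $e(\lambda)$ be the largest order of an element of a group $\pi_j(W)$, where $c\geq 1$ is arbitrary, $W$ is a $c$-connected double suspension of characteristic $p^r$, and $j\le\lambda c$. We prove in theorem \ref{sharp} that
\begin{equation}\label{answer}
e(\lambda)=p^{r+k}\qquad\text{whenever}\quad p^k<\lambda\le p^{k+1},
\end{equation}
and that this value is attained by finite complexes. \emph{Every step of Barratt's estimate is therefore optimal, both in the power of $p$ and in the multiple of the connectivity at which this power first occurs.} We deduce in theorem \ref{noexp} that for every $s\ge 2$ \emph{there is an $s$-fold suspension of finite type and of characteristic $p^r$ whose homotopy groups contain elements of order $p^j$ for all $j$.} The characteristic thus imposes no bound at all on the exponent, even when it is equal to an odd prime $p$.

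\bigskip

Our approach has points in common with the method of L.~Breen and R.~Mikhailov \cite{BM}. They study the homotopy of Moore spaces through the derived Lie functors, which occur in the spectral sequence of E.~Curtis \cite{Curtis}. They compute these over the integers, by means of Koszul complexes attached to a two-term resolution, and they settle extension problems by insisting on functoriality. One of their results is the appearance of a group $\Z/9$ in the derived cubical Lie functor of $\Z/3$, which accounts for $\pi_5M(\Z/3,2)$. We consider a natural transformation rather than a single group, namely the transformation of derived Lie functors of degree $n$ induced by reduction modulo $p^r$. A computation with a Koszul complex in \S\ref{sec:order} shows that its order is exactly $p^{r+k}$ when $n=p^k$. We use the form of the derived Lie functors defined by homotopy orbits. Accordingly, the lower central series is replaced by the closely related Goodwillie tower of the identity \cite{Good3}, \cite{BD}.

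\bigskip

A natural transformation may have large order even though each of its values has small order. The computation just mentioned only produces elements of large order in the homology of a \emph{family} of Moore spectra, parametrized by a finite complex $B$. The main new step, carried out in \S\ref{sec:real}, replaces such a family by a single finite spectrum. We first encode a covering of $B$ in one module over a Lubin--Tate spectrum of large height, with one deformation parameter for each vertex of $B$. This construction was suggested by M.~Hochster's formula for the local cohomology of a Stanley--Reisner ring \cite[\S 5.3]{BH}. We then descend to the sphere spectrum, using the fact that Lubin--Tate theory is a pro-Galois extension of the $K(h)$-local sphere \cite{DH}, \cite{Rognes}.

\bigskip

In \S\ref{sec:hopf} we prepare two classical tools. James--Hopf invariants prevent our elements from being killed in the Goodwillie tower (for earlier uses of these invariants in the calculus of functors see \cite{AK2}, \cite{Behrens}). James periodicity moves the elements into the range in which the $n$th stage of the tower computes the actual homotopy groups. The results on homotopy groups are assembled in \S\ref{sec:appl}.

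\section{Derived functors}\label{sec:der}

Throughout, $p$ is a prime, $q=p^r$ with $r\geq 1$, and $G=\Sigma_n$ with $n\ge 2$. We write $\rho$ for the permutation representation $\R^n$ of $G$.

\subsection{Homogeneous functors}
We work in the $\infty$-category of spectra \cite{HA}, with smash product $\ot$ and unit $\Sph$. A pointed space which occurs in a formula involving spectra stands for its suspension spectrum. By a $G$-spectrum we mean a functor from $BG$ to spectra. For a $G$-spectrum $C$, a spectrum $X$, and a module $Y$ over a commutative ring spectrum $E$, we set
\[
F_C(X)=(C\ot X^{\ot n})_{hG},\qquad F^E_C(Y)=(C\ot Y^{\ot_E n})_{hG}.
\]
These functors preserve filtered colimits, and
\begin{equation}\label{absorb}
F_C(X\ot M)\simeq F_{C\ot M^{\ot n}}(X).
\end{equation}

We say that $C$ is \emph{finite free} if it lies in the thick subcategory generated by $G_+$. In that case the functor $Q\mapsto (C\ot Q)_{hG}$ preserves limits, and $(C\ot Q)_{hG}$ lies in the thick subcategory generated by the underlying spectrum of $Q$. Both assertions are clear for $C=G_+$ and follow in general. For the same reason, $C\ot Q$ is finite free whenever $C$ is finite free and the underlying spectrum of $Q$ is finite.

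\subsection{The Lie functors and the Goodwillie tower}\label{ss:tower}
Let $\Le^n$ be the $n$th Lie functor, and let $\Lie(n)$ be the multilinear component of $\Le^n(\Z^n)$. The left-normed brackets which begin with a fixed generator form a basis of $\Lie(n)$. This $G$-module is therefore free of rank one over $\Z[\Sigma_{n-1}]$, and so is
\[
L:=\Lie(n)\ot\mathrm{sgn}.
\]
We will use the following facts regarding the Goodwillie tower $\{P_n\}$ of the identity functor of pointed spaces.

\begin{enumerate}
\item[(G1)] The fibre of $P_n(W)\to P_{n-1}(W)$ is naturally $\Omega^\infty F_{\partial_n}(W)$ for a certain $G$-spectrum $\partial_n$. If $W$ is $c$-connected with $c\geq 1$, the map $W\to P_n(W)$ is $((n+1)c+1)$-connected \cite{Good2}, \cite{Good3}.
\item[(G2)] The $G$-spectrum $\partial_n$ is the Spanier--Whitehead dual of a finite pointed $G$-complex $\Delta_n$, which has the homotopy type of a wedge of $(n-1)!$ spheres of dimension $n-1$. One has $H_{1-n}(\partial_n)\simeq L$ \cite{Johnson}, \cite{AM}, \cite{AK1}.
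\item[(G3)] The $n$-excisive approximation of $U\mapsto\Omega^a\Sigma^bU$ is $U\mapsto \Omega^aP_n(\Sigma^bU)$. The functors $\Omega^\infty F_C$ on pointed spaces are $n$-homogeneous, and every natural transformation $\Omega^\infty F_C\to\Omega^\infty F_{C'}$ is induced, up to homotopy, by a map of $G$-spectra $C\to C'$ \cite[\S\S 1--5]{Good3}.
\end{enumerate}

By (G2), the homology of $F_{\partial_n}(X)$ is, up to a shift, the hyperhomology of $G$ with coefficients in $L\ot V^{\ot n}$, where $V$ is the integral chain complex of $X$. This is the form of the derived Lie functor with which we will be concerned.

\subsection{Koszul complexes}
The $n$th tensor power of the resolution $\Z\stackrel{q}{\to}\Z$ of $\Z/q$ is the complex of $G$-modules
\[
\Kos:\qquad \Lambda^n(\Z^n)\stackrel{q\kappa}{\la}\cdots\stackrel{q\kappa}{\la}\Lambda^1(\Z^n)\stackrel{q\kappa}{\la}\Z .
\]
Here $\Lambda^j(\Z^n)$ is placed in homological degree $j$, the group $G$ permutes the basis $\varepsilon_1,\dots,\varepsilon_n$ of $\Z^n$, and $\kappa$ is the derivation for which $\kappa(\varepsilon_i)=1$. Let $M=\Sph/q$ be the Moore spectrum with cells in dimensions $0$ and $1$. Under the identification of $H\Z$-modules with chain complexes, the $G$-spectrum $H\Z\ot M^{\ot n}$ corresponds to $\Kos$.

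\section{Derived Lie functors and reduction modulo $p^r$}\label{sec:order}

\subsection{The order of the reduction map}
The effect of the reduction $V\to V\ot^{\mathbb L}\Z/q$ on the derived Lie functor is induced by the inclusion $L\to L\ot \Kos$. We regard this inclusion as a hypercohomology class
\[
\iota\in \mathbb H^0(G;\End(L)\ot\Kos),
\]
represented by the element $\mathrm{id}_L\ot 1$.

\begin{prop}\label{order}
If $n=p^k$, the class $\iota$ has order $p^{r+k}$.
\end{prop}

\begin{proof}
The homology of $\Kos$ is annihilated by $q$, so that we may localize all modules at $p$. We set $A_j=\End(L)\ot\Lambda^j(\Zp^n)$. The element $\sum_i\mathrm{id}\ot\varepsilon_i$ of $A_1$ is invariant and has boundary $qn\cdot \mathrm{id}$. Hence $qn\,\iota=0$.

For the lower bound, observe first that
\begin{equation}\label{killed}
j\cdot H^i(G;A_j)=0\qquad (i>0,\ 1\le j\le n).
\end{equation}
Indeed, $A_j$ is induced from a sign twist of the $\Sigma_j\times\Sigma_{n-j}$-module $\End(L)$. The subgroup $\Sigma_{j-1}\times\Sigma_{n-j}$ has index $j$ in $\Sigma_j\times\Sigma_{n-j}$ and fixes a letter. The module $L$ is free over this subgroup, and so is its tensor product with any lattice. Shapiro's lemma and the transfer now give \eqref{killed}.

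Suppose that $a\iota=0$ for an integer $a$, and let $\delta$ be the differential on group cochains. After an adjustment of signs, there are cochains $f_j\in C^{j-1}(G;A_j)$ such that
\[
q\kappa f_1=a\cdot\mathrm{id},\qquad \delta f_j=q\kappa f_{j+1}\quad(1\le j\le n),
\]
where $f_{n+1}=0$. Consider the fractional ideals
\[
J_j=\sum_{l=j}^n\Zp\cdot\frac{q^{\,l-j}\,j!}{l!}\subset\mathbb Q .
\]
They satisfy $J_n=\Zp$ and $J_{j-1}=\Zp+(q/j)J_j$. We construct, by descending induction on $j$, cocycles
\[
z_j\in C^{j-1}(G;J_jA_j)\qquad\text{with}\quad \kappa z_j=\kappa f_j .
\]
Take $z_n=f_n$. Suppose that $z_j$ is given and that $j\geq 2$. Since the $G$-module $J_jA_j$ is isomorphic to $A_j$, it follows from \eqref{killed} that $z_j=\delta b_j$ for some $b_j\in C^{j-2}(G;j^{-1}J_jA_j)$. We put $z_{j-1}=f_{j-1}-q\kappa b_j$. This cochain has values in $J_{j-1}A_{j-1}$. It satisfies $\kappa z_{j-1}=\kappa f_{j-1}$ because $\kappa^2=0$, and $\delta z_{j-1}=q\kappa f_j-q\kappa z_j=0$.

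The $p$-adic valuation of $l!$ is at most $l-1$. Hence $J_1=\Zp$, so that no denominators remain at the last step. We have obtained an invariant element
\[
z_1=\sum_{i=1}^n\varphi_i\ot\varepsilon_i\in A_1\qquad\text{with}\quad q\sum_{i=1}^n\varphi_i=a\cdot\mathrm{id}.
\]
By invariance the endomorphisms $\varphi_i$ are conjugate to each other, and $\varphi_n$ commutes with $\Sigma_{n-1}$. Thus $\varphi_n$ is right multiplication by an element of $\Zp[\Sigma_{n-1}]$, and its trace is $(n-1)!\,b$ for some $b\in\Zp$. Taking traces, we find that $a\,(n-1)!=qn\,(n-1)!\,b$. It follows that $p^{r+k}$ divides $a$.
\end{proof}

For $n=q=3$ the order is $9$. This should be compared with the group $\Z/9$ computed in the appendix of \cite{BM}.

\subsection{Families over a finite complex}
We now convert $\iota$ into a homotopy class.

\begin{prop}\label{family}
Let $n=p^k$. There exist a finite free $G$-complex $\wB$, an integer $d\geq0$ and an element
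\[
\xi\in\pi_d\big((\wB_+\ot\partial_n\ot M^{\ot n})_{hG}\big)
\]
such that $p^{r+k-1}\xi$ has non-zero Hurewicz image in homology with coefficients in $\Zp$.
\end{prop}

\begin{proof}
Set $Q=\Delta_n\ot\partial_n\ot M^{\ot n}$. The coevaluation $\Sph\to\Delta_n\ot\partial_n$ and the bottom cell of $M$ define an equivariant map $\Sph\to Q$. By (G2), $H\Z\ot Q$ corresponds to the complex $\End(L)\ot\Kos$, and the image of our map in $\pi_0\big((H\Z\ot Q)^{hG}\big)$ is $\iota$.

Choose a model of $BG$ with finite skeleta. Since $\Kos$ is concentrated in degrees $0,\dots,n$, restriction to the $(n+1)$-skeleton is injective on the group $\mathbb H^0(G;\End(L)\ot\Kos)$. This skeleton is homotopy equivalent to a compact submanifold $U$ of codimension zero in some $\R^d$. The double $N$ of $U$ is a closed hypersurface in $\R^{d+1}$, hence stably parallelizable, and it retracts onto $U$. Let $\wN\to N$ be the principal $G$-covering classified by $N\to U\to BG$. The pullback of $\iota$ to $N$ still has order $p^{r+k}$.

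Atiyah duality \cite{Atiyah}, in its form with local coefficients \cite{Klein}, provides an equivalence
\[
\mathrm{Map}(\wN_+,Q')^{hG}\simeq\Sigma^{-d}(\wN_+\ot Q')_{hG}
\]
which is natural in the $G$-spectrum $Q'$. We apply it to the map $Q\to H\Z\ot Q$. The composite $\wN_+\to\Sph\to Q$ then becomes an element of $\pi_d\big((\wN_+\ot Q)_{hG}\big)$ whose Hurewicz image has order $p^{r+k}$. Finally, the $G$-spectrum $\wN_+\ot\Delta_n$ is a direct summand of $(\wN\times\Delta_n)_+$, and we take $\wB=\wN\times\Delta_n$.
\end{proof}

\section{Coverings and tensor powers}\label{sec:real}

Our aim in this section is to replace the factor $\wB_+$ in proposition \ref{family} by the $n$th smash power of a finite spectrum.

\subsection{A gluing functor}
Let $E$ be a commutative ring spectrum and $x_1,\dots,x_m\in\pi_0E$. We write $E/x_i^\infty$ for the cofibre of $E\to E[1/x_i]$, and we set
\[
E[1/\mathbf x]=E[1/(x_1\cdots x_m)],\qquad E/\mathbf x^\infty=E/x_1^\infty\ot_E\cdots\ot_E E/x_m^\infty .
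\]
There is a canonical projection $E[1/\mathbf x]\to E/\mathbf x^\infty$. The category of $m$-dimensional cubical diagrams of $E$-modules will be endowed with the objectwise tensor product, and $\tfib(\X)$ denotes the total fibre of such a cube $\X$.

\begin{lemma}\label{glue}
There exist a symmetric monoidal functor $T$ from $m$-cubes of $E$-modules to $E$-modules, and natural maps
\[
\tfib(\X)\ot_E E[1/\mathbf x]\la T(\X)\la \tfib(\X)\ot_E E/\mathbf x^\infty
\]
whose composite is induced by the canonical projection.
\end{lemma}

\begin{proof}
Suppose first that $m=1$, and write $x=x_1$. For an arrow $A\to A'$ we put
\[
T_x(A\to A')=A[1/x]\times_{A'[1/x]}A'.
\]
This is a pullback of lax symmetric monoidal functors along monoidal transformations, so that $T_x$ is lax symmetric monoidal. It preserves the unit. The projection of $T_x$ to $A[1/x]$ becomes an equivalence when $x$ is inverted, and its projection to $A'$ becomes an equivalence after tensoring with the cofibre $E/x$. Each of these two operations therefore turns the structure map $T_x(\alpha)\ot_ET_x(\beta)\to T_x(\alpha\ot_E\beta)$ into an equivalence. A module annihilated by both operations is zero. Hence $T_x$ is symmetric monoidal.

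Let $D$ be the fibre of $A\to A'$. The natural map $A\to T_x$ lies over $A'$ and induces the localization $D\to D[1/x]$ on the fibres. Its cofibre is thus $D\ot_EE/x^\infty$. We obtain natural maps
\[
D[1/x]\la T_x(A\to A')\la D\ot_E E/x^\infty
\]
whose composite is the projection.

For general $m$, let $T$ be the composite of the functors $T_{x_i}$, where $T_{x_i}$ is applied objectwise along the $i$th direction of the cube. The required maps are the horizontal composites of those just constructed. Their source and target are as stated because tensor products commute with fibres.
\end{proof}

\subsection{The module attached to a covering}

\begin{prop}\label{cover}
Let $B$ be a finite simplicial complex with vertex set $\{1,\dots,m\}$, and let $\wB\to B$ be a principal $G$-covering. There exist an $E$-module $Y$ and $G$-equivariant maps of $E$-modules
\[
\Sigma^{1-m}\wB_+\ot E[1/\mathbf x]\la Y^{\ot_En}\la\Sigma^{1-m}\wB_+\ot E/\mathbf x^\infty
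\]
whose composite is induced by the canonical projection.
\end{prop}

\begin{proof}
To a finite covering $B'\to B$ we attach an $m$-cube $\X_{B'}$ of pointed sets, indexed by the subsets $\sigma$ of $\{1,\dots,m\}$. The set $\X_{B'}(\sigma)$ consists of a base point and of the simplices of $B'$ which lie over $\sigma$. It is reduced to the base point when $\sigma$ is empty or is not a simplex of $B$. For $\emptyset\ne\tau\subset\sigma$, the map $\X_{B'}(\sigma)\to\X_{B'}(\tau)$ sends a simplex to its face over $\tau$.

The homotopy colimit of $\X_{B'}$ over the non-empty subsets is the barycentric subdivision of $B'$, with a disjoint base point. The total cofibre of the cube is therefore $\Sigma B'_+$, and
\[
\tfib(E\ot\X_{B'})\simeq\Sigma^{1-m}B'_+\ot E
\]
naturally in $B'$. In addition, the objectwise smash product $\X_{B'}\wedge\X_{B''}$ is $\X_{B'\times_BB''}$.

Let $B_1=\wB\times_G\{1,\dots,n\}$ be the associated $n$-sheeted covering, and set $Y=T(E\ot\X_{B_1})$. In the $n$-fold fibre product of $B_1$ over $B$, the tuples with pairwise distinct entries form a $G$-stable union of components, isomorphic to $\wB$. Hence $\X_{\wB}$ is an equivariant retract of $\X_{B_1}^{\wedge n}$. Since $T$ is symmetric monoidal, $T(E\ot\X_{\wB})$ is an equivariant retract of $Y^{\ot_En}$. It remains to apply lemma \ref{glue} to the cube $E\ot\X_{\wB}$.
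\end{proof}

\subsection{Lubin--Tate spectra}\label{ss:LT}
From now on $E=E_h$ is the Lubin--Tate spectrum of the Honda formal group of height $h$ over $\mathbb F_{p^h}$. Its coefficient ring is
\[
E_*=\mathbb W(\mathbb F_{p^h})[[u_1,\dots,u_{h-1}]][u^{\pm1}],\qquad |u|=2 .
\]
We write $E/\mathfrak m$ for the iterated cofibre of $p,u_1,\dots,u_{h-1}$ on $E$. The following properties are standard.

\begin{enumerate}
\item[(E1)] $E$ is a commutative ring spectrum \cite{GH}. It is Landweber exact \cite{Land} for a map $BP_*\to E_*$ which sends $v_i$ to $u_iu^{p^i-1}$ for $0<i<h$.
\item[(E2)] Let $V$ be a finite spectrum of type $h$. A map of $E$-modules is a $K(h)$-equivalence if and only if it becomes an equivalence under $-\ot V$, and if and only if it does so under $-\ot_EE/\mathfrak m$. If $P$ is a perfect $E$-module, each homotopy group of $P\ot V$ is finite. There is a tower $\{V_i\}$ of finite spectra of type $h$ under $\Sph$ such that $P\simeq\lim_i P\ot V_i$ for every perfect $E$-module $P$ \cite[\S\S 4, 7, 8]{HS}.
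\item[(E3)] The $E_*$-algebra $\pi_*L_{K(h)}(E^{\ot n})$ is the algebra of continuous $E_*$-valued functions on $\mathbb G^{n-1}$, where $\mathbb G$ is the extended Morava stabilizer group. The multiplication $L_{K(h)}(E^{\ot n})\to E$ induces evaluation at the identity element \cite{DH}, \cite{Hovey}.
\end{enumerate}

The first lemma shows that the composite map in proposition \ref{cover} retains any given homology class once the height is large enough.

\begin{lemma}\label{detect}
Let $Z$ be a finite spectrum, let $\zeta\in\pi_*Z$ have non-zero image in $H_*(Z;\Zp)$, and let $m\geq1$. For $h$ sufficiently large and $(x_1,\dots,x_m)=(u_{h-m},\dots,u_{h-1})$, the image of $\zeta\ot(x_1\cdots x_m)^{-1}$ in $\pi_*(Z\ot E/\mathbf x^\infty)$ is non-zero.
\end{lemma}

\begin{proof}
The image $z$ of $\zeta$ in $BP_*Z$ is non-zero, since the Hurewicz map factors through $BP$. By Landweber's filtration theorem \cite{Land}, $BP_*Z$ has a finite filtration by subcomodules whose quotients are shifts of the comodules $BP_*/I_i$, where $I_0=0$ and $I_i=(p,v_1,\dots,v_{i-1})$. Let $\bar z\neq0$ be the leading term of $z$ for this filtration. Choose $j\geq1$ so large that all the indices $i$ which occur are at most $j$, and that $\bar z$ is a polynomial in $v_1,\dots,v_{j-1}$. Let $h\geq j+m$.

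By (E1), $E_*Z$ inherits a filtration whose quotients are shifts of the modules $E_*/I_i$. Each of these has the form $A[[x_1,\dots,x_m]][u^{\pm1}]$, where $A$ is a power series ring in the remaining variables. The homogeneous polynomial $\bar z$ maps to a non-zero element of the corresponding ring $A[u^{\pm1}]$.

The sequence $x_1,\dots,x_m$ is regular on $E_*$ and on each of these quotients. The complex $\bigotimes_l(E_*\to E_*[1/x_l])$ is therefore a flat resolution of the module $\pi_*(E/\mathbf x^\infty)$, and the higher Tor groups of this module with each $E_*/I_i$ vanish. It follows that
\[
\pi_*(Z\ot E/\mathbf x^\infty)=E_*Z\ot_{E_*}\pi_*(E/\mathbf x^\infty),
\]
and that this group has a filtration whose quotients are free $A[u^{\pm1}]$-modules on the monomials $x_1^{-a_1}\cdots x_m^{-a_m}$ with all $a_l\geq1$. The leading term of our element is $\bar z\cdot(x_1\cdots x_m)^{-1}$, which is non-zero.
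\end{proof}

\subsection{Descent to the sphere spectrum}

\begin{lemma}\label{descent}
Let $P$ be an $E$-module, $V$ a finite spectrum of type $h$, and $X=P\ot V$. For every $G$-spectrum $C$, the natural map $F_C(X)\to F_C^E(X)$ is surjective on homotopy groups.
\end{lemma}

\begin{proof}
The group $G$ acts on the commutative ring spectrum $R=L_{K(h)}(E^{\ot n})$, and the multiplication $\mu:R\to E$ is equivariant for the trivial action on $E$. By (E3), the idempotents $\chi\in\pi_0R$ with $\mu(\chi)=1$ are the characteristic functions of the open and closed neighbourhoods of the identity in $\mathbb G^{n-1}$. They are permuted by $G$, and the product over an orbit is invariant. We may therefore choose $G$-invariant idempotents $\chi_1,\chi_2,\dots$ whose supports form a decreasing basis of neighbourhoods of the identity.

The localization $R_j=R[\chi_j^{-1}]$ is a direct factor of $R$ as a commutative ring spectrum with $G$-action. By the universal property of localization, $\mu$ factors equivariantly through $R_\infty=\operatorname{colim}_jR_j$. The homotopy of $R_\infty\ot_EE/\mathfrak m$ consists of the germs at the identity of locally constant functions with values in $\pi_*(E/\mathfrak m)$. The map $R_\infty\to E$ is thus an equivalence modulo $\mathfrak m$. By (E2), both $E^{\ot n}\to R$ and $R_\infty\to E$ become equivalences after tensoring with $V$.

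Now $X^{\ot n}=P^{\ot n}\ot V^{\ot n}$ is a module over $E^{\ot n}$ in $G$-spectra. Since it has $V$ as a tensor factor, the outer arrows in the sequence of equivariant maps
\[
X^{\ot n}\la X^{\ot n}\ot_{E^{\ot n}}R\la X^{\ot n}\ot_{E^{\ot n}}R_\infty\la X^{\ot n}\ot_{E^{\ot n}}E=X^{\ot_En}
\]
are equivalences. The middle arrow is a filtered colimit of equivariantly split epimorphisms. After applying $(C\ot-)_{hG}$, it is therefore surjective on homotopy groups.
\end{proof}

We can now state the result of this section.

\begin{theorem}\label{real}
Let $\theta:C\to C'$ be a map of $G$-spectra with $C'$ finite free, and let $\wB$ be a finite free $G$-complex. Suppose that an element $\xi\in\pi_*\big((\wB_+\ot C)_{hG}\big)$ and an integer $\ell$ are such that $\ell\,\theta_*(\xi)$ has non-zero Hurewicz image in $H_*\big((\wB_+\ot C')_{hG};\Zp\big)$. Then there exist a finite spectrum $Y$ and an element $\eta\in\pi_*F_C(Y)$ such that
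\[
\ell\,\theta_*(\eta)\ne0\quad\text{in }\pi_*F_{C'}(Y).
\]
\end{theorem}

\begin{proof}
Up to homotopy equivalence, we may assume that $B=\wB/G$ is a finite simplicial complex, with $m$ vertices say. We set $Z=(\wB_+\ot C)_{hG}$ and $Z'=(\wB_+\ot C')_{hG}$. The spectrum $Z'$ is finite. Choose $E$ and $x_1,\dots,x_m$ by applying lemma \ref{detect} to $\ell\,\theta_*(\xi)\in\pi_*Z'$. We will call a homotopy class $\eta$ of $F_C(-)$ or of $F^E_C(-)$ \emph{good} if $\ell\,\theta_*(\eta)\neq0$. Any class which maps to a good class is itself good.

\medskip\noindent{\it Step 1.} Proposition \ref{cover} provides an $E$-module $Y_1$ and maps
\[
\Sigma^{1-m}Z\ot E[1/\mathbf x]\la F^E_C(Y_1)\la\Sigma^{1-m}Z\ot E/\mathbf x^\infty ,
\]
which are natural in $C$. Let $\eta_1$ be the image of $\xi\ot(x_1\cdots x_m)^{-1}$ under the first map. The element $\ell\,\theta_*(\eta_1)$ is sent to $\ell\,\theta_*(\xi)\ot(x_1\cdots x_m)^{-1}$ in the homotopy of $\Sigma^{1-m}Z'\ot E/\mathbf x^\infty$. Hence $\eta_1$ is good.

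\medskip\noindent{\it Step 2.} The module $Y_1$ is a filtered colimit of perfect $E$-modules. The class $\eta_1$ therefore comes from a good class $\eta_2\in\pi_*F_C^E(P)$ with $P$ perfect.

\medskip\noindent{\it Step 3.} Let $\{V_i\}$ be the tower in (E2). The equivariant map
\[
P^{\ot_En}\la\lim_i\,(P\ot V_i)^{\ot_En}=\lim_i\,P^{\ot_En}\ot V_i^{\ot n}
\]
is an equivalence. Indeed, the diagonal is cofinal in $\mathbb N^n$, so that the limit may be computed one factor at a time. Since $C'$ is finite free, it follows that $F^E_{C'}(P)\simeq\lim_iF^E_{C'}(P\ot V_i)$, and that every homotopy group in this tower is finite. The $\lim^1$ term thus vanishes, and $\ell\,\theta_*(\eta_2)$ remains non-zero at some stage $i$. For this $i$, the image $\eta_3\in\pi_*F^E_C(P\ot V_i)$ of $\eta_2$ is good.

\medskip\noindent{\it Step 4.} By lemma \ref{descent}, $\eta_3$ lifts to a good class in $\pi_*F_C(P\ot V_i)$. The spectrum $P\ot V_i$ is a filtered colimit of finite spectra, so that this lift comes from a good class $\eta\in\pi_*F_C(Y)$ with $Y$ finite.
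\end{proof}

\section{Hopf invariants and periodicity}\label{sec:hopf}

\subsection{The James--Hopf maps}
Let $t\geq2$. The space $\Conf_n(\R^t)$ of ordered configurations of $n$ points in $\R^t$ has the equivariant homotopy type of a finite free $G$-complex. Its homology is free abelian and concentrated in the degrees $i(t-1)$ with $0\le i\le n-1$, and the top group has rank $(n-1)!$ \cite[Part III]{CLM}. The $G$-spectrum
\[
C_t=\Sigma^t\,\Conf_n(\R^t)_+\ot S^{-t\rho}
\]
is therefore finite free. The group $H_{1-n}(C_t)$ is free abelian of rank $(n-1)!$, and the rest of the homology of $C_t$ lies in degrees at most $2-n-t$.

For a connected pointed space $V$, the Snaith splitting \cite{Snaith}, \cite{CMT} is a natural equivalence
\[
\Sigma^\infty\Omega^t\Sigma^tV\simeq\bigoplus_{i\geq1}\big(\Conf_i(\R^t)_+\ot V^{\ot i}\big)_{h\Sigma_i}.
\]
Its $n$th summand is $\Sigma^{-t}F_{C_t}(\Sigma^tV)$. The adjoint of the projection onto this summand is the James--Hopf map
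\[
H:\Omega^t\Sigma^tV\la\Omega^{\infty}\Sigma^{-t}F_{C_t}(\Sigma^tV).
\]

\begin{prop}\label{hopf}
There is a map of $G$-spectra $\theta:\partial_n\to C_t$ with the following properties.
\begin{enumerate}
\item If $W$ is a $(t+1)$-fold suspension and $j>t$, the homomorphism $\theta_*:\pi_jF_{\partial_n}(W)\to\pi_jF_{C_t}(W)$ factors through the canonical homomorphism $\pi_jF_{\partial_n}(W)\to\pi_jP_n(W)$.
\item The map $\theta$ induces an isomorphism on $H_{1-n}$. The homology of its cofibre is thus concentrated in degrees at most $2-n-t$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $V=\Sigma U$ and $W=\Sigma^{t+1}U$, and regard $H$ as a transformation between functors of $U$. Its target is $n$-homogeneous. By (G3), $H$ factors through $\Omega^tP_n(W)$, and its restriction to the $n$th layer is induced by a map of $G$-spectra
\[
\partial_n\ot S^{(t+1)\rho-t}\la C_t\ot S^{(t+1)\rho-t}.
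\]
Cancelling the invertible factor, we obtain a map $\theta$ which satisfies (1).

In order to prove (2), let $U$ be a wedge of $n$ spheres of the same large dimension, so that $W=S^b\vee\dots\vee S^b$. Set $j=nb+1-n$. Collapsing one of the spheres defines $n$ commuting idempotents on every homotopy or homology group which is functorial in $U$. We call their common kernel the multilinear part. It is a natural direct summand. The multilinear part of $\pi_*F_C(W)$ is $\pi_*(C\ot S^{nb})$, and similarly in homology, while the layers of degree less than $n$ have no multilinear part. The multilinear part of $\pi_jP_n(W)$ is therefore $\pi_{1-n}(\partial_n)=H_{1-n}(\partial_n)$. For $b$ large, the Snaith summands with $i>n$ have no homology in degree $j-t$, so that the multilinear part of $H_{j-t}(\Omega^tW)$ is $H_{1-n}(C_t)$.

Let $i_1,\dots,i_n$ be the inclusions of the spheres into $W$. For each permutation $\sigma$ of $\{2,\dots,n\}$, the left-normed Whitehead product
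\[
w_\sigma=[i_1,i_{\sigma(2)},\dots,i_{\sigma(n)}]\in\pi_j(W)
\]
is multilinear, and so defines an element $\bar w_\sigma\in H_{1-n}(\partial_n)$. By construction, $\theta_*(\bar w_\sigma)$ is the Hurewicz image in $H_{j-t}(\Omega^tW)$ of the adjoint of $w_\sigma$. The iterated homology suspension carries it to the Hurewicz image of the corresponding Samelson product. This is, up to sign, the graded commutator $[g_1,g_{\sigma(2)},\dots,g_{\sigma(n)}]$ in the tensor algebra $H_*(\Omega W)$ on generators $g_1,\dots,g_n$. The only monomial beginning with $g_1$ in this commutator is $g_1g_{\sigma(2)}\cdots g_{\sigma(n)}$. Reading off the coefficients of such monomials, we obtain a surjective composite
\[
H_{1-n}(\partial_n)\stackrel{\theta_*}{\la}H_{1-n}(C_t)\la\Z^{(n-1)!}.
\]
All three groups are free abelian of rank $(n-1)!$, so that $\theta_*$ is an isomorphism.
\end{proof}

\subsection{Periodicity}
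The next lemma is a form of James periodicity \cite{Atiyah}. It plays for us the role which d\'ecalage plays in \cite{BM}.

\begin{lemma}\label{period}
Let $\theta:C\to C'$ be a map of $G$-spectra which are bounded below, $X$ a finite spectrum, and $a$ an integer. There is an integer $N_0\geq1$ such that, for every multiple $N\geq 0$ of $N_0$, the homomorphism
\[
\theta_*:\pi_{a+nN}F_C(\Sigma^NX)\la\pi_{a+nN}F_{C'}(\Sigma^NX)
\]
is isomorphic to $\theta_*:\pi_aF_C(X)\to\pi_aF_{C'}(X)$.
\end{lemma}

\begin{proof}
We have
\[
\Sigma^{-nN}F_C(\Sigma^NX)\simeq(S^{N\rho-Nn}\ot C\ot X^{\ot n})_{hG},
\]
and the connectivity of the spectrum within the parentheses does not depend on $N$. Let $A$ be a finite $G$-skeleton of $EG$ of sufficiently large dimension. Inserting a factor $A_+$ within the parentheses does not change $\pi_a$, for any $N$ and for both $C$ and $C'$.

The vector bundle $A\times_G\rho$ over the finite complex $A/G$ becomes trivial on a finite covering. Its rational Pontryagin classes vanish, so that its reduced class in real $K$-theory has finite order. The sum of $N_0$ copies of this bundle is thus trivial for some $N_0\geq 1$. Whenever $N_0$ divides $N$, a trivialization gives an equivalence of $G$-spectra $A_+\ot S^{N\rho-Nn}\simeq A_+$, and the lemma follows.
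\end{proof}

\section{Homotopical applications}\label{sec:appl}

We assume in this section that $q=p^r>2$. The identity of the Moore spectrum $M=\Sph/q$ then has order $q$.

\subsection{Elements of order $p^{r+k}$}

\begin{theorem}\label{main}
For every $k\geq0$ there exist a finite complex $V$ and integers $a$ and $N_0\geq 1$ with the following property. For every multiple $N\geq0$ of $N_0$, the space $\Sigma^NV$ is a double suspension of characteristic $p^r$, and the group
\[
\pi_{a+p^kN}(\Sigma^NV)
\]
contains an element of order $p^{r+k}$.
\end{theorem}

\begin{proof}
For $k=0$ a Moore space of sufficiently large dimension will do. Let $k\geq1$ and $n=p^k$. We choose $\wB$, $d$ and $\xi$ as in proposition \ref{family}, then an integer $t\geq\dim\wB+2$, and finally $\theta:\partial_n\to C_t$ as in proposition \ref{hopf}. The cofibre of
\[
\theta_*:(\wB_+\ot\partial_n\ot M^{\ot n})_{hG}\la(\wB_+\ot C_t\ot M^{\ot n})_{hG}
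\]
has its homology in degrees at most $\dim\wB+(2-n-t)+n\le0$. This map is therefore injective on $H_d$, and $p^{r+k-1}\theta_*(\xi)$ has non-zero Hurewicz image.

We apply theorem \ref{real} to the map $\partial_n\ot M^{\ot n}\to C_t\ot M^{\ot n}$, with $\ell=p^{r+k-1}$. Let $Y$ be the resulting finite spectrum, and put $X=Y\ot M$. Then $q\cdot\mathrm{id}_X=0$, and by \eqref{absorb} there is an element
\[
\eta\in\pi_{a'}F_{\partial_n}(X)\qquad\text{with}\quad p^{r+k-1}\theta_*(\eta)\neq0 .
\]

For $N$ large, $\Sigma^NX$ is the suspension spectrum of a finite complex $W_N$, and we may arrange that $W_{N+1}=\Sigma W_N$. The connectivity of $W_N$ is $N+c_0$ for some constant $c_0$. Once $N$ is large enough, $W_N$ is a $(t+1)$-fold suspension, and its identity is annihilated by $q$ by the Freudenthal suspension theorem.

Let $N_0$ be given by lemma \ref{period}. For each large multiple $N$ of $N_0$ we obtain an element $\eta_N\in\pi_{a'+nN}F_{\partial_n}(W_N)$ with $p^{r+k-1}\theta_*(\eta_N)\neq0$. By proposition \ref{hopf} (1), the image of $\eta_N$ in $\pi_{a'+nN}P_n(W_N)$ is not annihilated by $p^{r+k-1}$. For $N$ large we also have
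\[
a'+nN\le(n+1)(N+c_0),
\]
so that by (G1) this image lifts to $\pi_{a'+nN}(W_N)$. The latter is a finite $p$-group, since $W_N$ is a simply connected finite complex whose reduced homology is annihilated by $q$. It therefore contains an element of order $p^{r+k}$.

Let $N_1$ be a multiple of $N_0$ from which on all these assertions hold. We take $a=a'+nN_1$, and we let $V$ be the wedge of $W_{N_1}$ with a mod $q$ Moore space of large dimension. The second summand ensures that the characteristic of every $\Sigma^NV$ is exactly $q$.
\end{proof}

\subsection{The rate of growth}
Recall the function $e(\lambda)$ defined in the introduction.

\begin{theorem}\label{sharp}
For every $k\geq0$ there is a constant $b=b(p,r,k)$ with the following property. For each $c\geq1$, some finite $c$-connected double suspension $W$ of characteristic $p^r$ has an element of order $p^{r+k}$ in a group $\pi_j(W)$ with
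\[
j\le p^kc+b .
\]
Consequently $e(\lambda)=p^{r+k}$ whenever $p^k<\lambda\le p^{k+1}$.
\end{theorem}

\begin{proof}
In theorem \ref{main}, let $N$ be the smallest multiple of $N_0$ with $N\geq c$. The space $W=\Sigma^NV$ is $c$-connected, and $a+p^kN\le p^kc+b$ with $b=a+p^kN_0$. If $\lambda>p^k$, then $p^kc+b\le\lambda c$ for large $c$, so that $e(\lambda)\geq p^{r+k}$. For $\lambda\le p^{k+1}$, the opposite inequality is Barratt's theorem \eqref{barratt}.
\end{proof}

\subsection{Suspensions without a homotopy exponent}

\begin{theorem}\label{noexp}
For every $s\geq2$ there is an $s$-fold suspension $W$ of characteristic $p^r$, with finitely many cells in each dimension, whose homotopy groups contain elements of order $p^j$ for all $j$.
\end{theorem}

\begin{proof}
For each $k$, let $W(k)$ be one of the spaces $\Sigma^NV$ of theorem \ref{main}, with $N\geq s+k$. Apart from its base point, it has no cells of dimension less than $s+k$. The wedge $W=\bigvee_kW(k)$ is thus an $s$-fold suspension with finitely many cells in each dimension. The map $p^r\cdot\mathrm{id}_W$ is null-homotopic on each summand, and hence null-homotopic. Since every $W(k)$ is a retract of $W$, the characteristic of $W$ is $p^r$, and $\pi_*(W)$ contains elements of order $p^{r+k}$ for all $k$.
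\end{proof}

In particular, for $p$ odd, a suspension whose identity has order $p$ may have torsion of every order $p^j$ in its homotopy groups.

\begin{remark}
Nothing is lost for finite complexes by excluding $q=2$. Suppose that $2\cdot\mathrm{id}_X=0$ for a finite spectrum $X\neq0$. Then $X\ot\Sph/2\simeq X\oplus\Sigma X$. This is impossible, since by the Cartan formula the largest $i$ for which $Sq^i$ acts non-trivially on the cohomology increases by one when $X$ is replaced by $X\ot\Sph/2$.
\end{remark}

\begin{remark}
The finite complexes of theorem \ref{main} are obtained by compactness arguments, and our proof gives no estimate for their size or for the constant $b$. They depend on $k$, as does the height of the Lubin--Tate spectrum used to construct them. The complex of theorem \ref{noexp} is accordingly infinite, and we make no claim about the homotopy exponent of any single finite suspension.
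\end{remark}

\end{document}
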